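\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\MM{\mathbb M}
\def\TT{\mathbb T}
\def\bG{\mathbf G}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fn{\mathfrak n}
\def\fz{\mathfrak z}
\def\la{\langle}
\def\ra{\rangle}
\def\gr{\operatorname{gr}}
\def\pos{\operatorname{pos}}
\def\wt{\operatorname{wt}}
\def\SSupp{\operatorname{SS}}
\def\git{/\!\!/}
\def\tC{\widetilde C}
\def\Olog{\Omega_{\log}}

\begin{document}
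\title[Curious hard Lefschetz and twisted conjugacy classes]
{The curious hard Lefschetz theorem for twisted conjugacy classes and
character varieties of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group. We prove the curious hard
Lefschetz theorem for the intersection cohomology of every irreducible
component of every $G$-character variety of a closed or punctured oriented
surface. The local monodromies lie in closures of arbitrary, possibly twisted,
conjugacy classes, and no genericity is assumed. We prove the same theorem for
the symplectic leaves of Lu's Poisson structure $\pi_\theta$ on twisted
conjugacy classes. The main step is to show that the cohomology of a moduli
space of stable filtered local systems does not jump at the eigenvalues where
reducible local systems appear. This step also shows that if a product of
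conjugacy classes is dense in a semisimple group, then the product of their
closures contains an element with any given semisimple part.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}
Let $G$ be a connected complex semisimple group, $B$ and $B_-$ opposite Borel
subgroups, $T=B\cap B_-$, and $\theta$ an automorphism preserving $B$ and $T$.
In \cite{Lu}, J.-H.~Lu studied a Poisson structure $\pi_\theta$ on $G$ that is
tangent to the $\theta$-twisted conjugacy classes $C$. She showed that its
$T$-leaves are the nonempty intersections $C\cap BwB_-$, and that the
symplectic leaves in such an intersection have dimension
\begin{equation}\label{eq-rank}
\dim C-l(w)-\dim\ker(1+w\theta).
\end{equation}
These leaves enter the representation theory of quantum symmetric pairs
\cite{SZ}. When $C$ is a symmetric space, see \cite{BS} for the singularities
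of the $T$-leaf closures, and \cite{Ye} for cluster structures on $SL_n/SO_n$.

Twisted conjugacy classes give rise to symplectic varieties in a second way:
their products, reduced by $G$, are character varieties of surfaces. In both
cases one would like to know what the symplectic form says about the topology.
Hausel and Rodriguez-Villegas \cite{HRV} conjectured, for smooth character
varieties of $GL_n$, that it satisfies a hard Lefschetz theorem in which the
weight plays the role of the degree. Mellit \cite{Me} proved this for $GL_n$
and generic semisimple conjugacy classes. For a general reductive group, and
for singular varieties such as ${\rm Hom}(\pi_1,G)\git G$, the corresponding
statement about intersection cohomology is predicted by the $P=W$ conjecture
in the form proposed by de Cataldo and Maulik \cite{dCM}; see also \cite{FM}.

In this paper we prove that statement for all reductive groups and all
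twisted conjugacy classes, as well as its analogue for the leaves of
$\pi_\theta$.

\subsection{Statement of results}
Cohomology has complex coefficients unless stated otherwise, and $\gr_k$
denotes the $k$-th graded piece of the weight filtration. A class in $H^2$ of
a variety has weight at most $4$, so cup product with it maps $\gr_k$ to
$\gr_{k+4}$.

\begin{definition}
Let $H^*$ be the cohomology or intersection cohomology of a variety, with or
without compact support, let $\varpi$ be a class of degree $2$ on the variety,
and let $d$ be an even integer. We say that $H^*$ is {\it Lefschetz of center
$d$} for $\varpi$ if all its Hodge types are of the form $(p,p)$ and
\[
\varpi^k:\ \gr_{d-2k}H^j\longrightarrow \gr_{d+2k}H^{j+2k}
\]
is an isomorphism for all $j$ and all $k\geq0$.
\end{definition}

Let $\bG$ be a complex linear algebraic group whose identity component $G$ is
reductive. By a {\it class} we mean a $G$-conjugacy class in $\bG$. If
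$\theta$ has finite order and $\bG=G\rtimes\la\theta\ra$, the classes in
$G\theta$ are the $\theta$-twisted conjugacy classes. For $g,n\ge0$, connected
components $D_1,\dots,D_{2g}$ of $\bG$, and classes $C_1,\dots,C_n$, the
{\it character variety} is
\[
\cM=\Big\{(a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n)\in\prod D_i\times\prod
\overline{C_j}:\ \prod[a_i,b_i]\prod c_j=1\Big\}\git G .
\]
Each irreducible component $M$ of $\cM$ carries, on a dense open subset, the
Atiyah--Bott--Goldman symplectic form $\omega_M$ (see \S\ref{sub-main}).
Recall that $M$ and its normalization $M^\nu$ have the same intersection
cohomology.

\begin{theorem}\label{th-main}
Let $M$ be any irreducible component of $\cM$. There is a class
$\varpi\in H^2(M^\nu)$, equal to $[\omega_M]$ on a dense open subset, for which
$IH^*(M)$ and $IH^*_c(M)$ are Lefschetz of center $\dim M$.
\end{theorem}

\begin{theorem}\label{th-leaves}
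Let $G$ be semisimple, let $\theta$ preserve $B$ and $T$, and let $M$ be the
closure in $BwB_-$ of a symplectic leaf of $\pi_\theta$ in $C\cap BwB_-$. Then
the conclusion of Theorem \ref{th-main} holds for $M$ and the symplectic form
of the leaf. The center is the rank \eqref{eq-rank}.
\end{theorem}

\begin{corollary}\label{co-num}
Let $M$ be as in either theorem, $d=\dim M$, and
$h^{p,j}=\dim\gr_{2p}IH^j(M)$. Then $h^{p,j}=h^{d-p,\,j+d-2p}$. The space
$\gr_0IH^j_c(M)$ has dimension $1$ for $j=d$ and vanishes otherwise. In
particular, if $M$ is smooth and $d>0$, its dual boundary complex has the
rational homology of the sphere $S^{d-1}$.
\end{corollary}

The last assertion is the rational homology version of a conjecture of
\cite{KNPS}.

To prove Theorem \ref{th-main} we add one puncture and choose an invariant
Borel subgroup at every puncture. Geometric invariant theory then gives a
family $\mu:X\to T_0$ of symplectic orbifolds. Here $T_0$ is a coset of a
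subtorus of $T$, equal to $T$ when $G$ is semisimple, and $\mu$ records the
eigenvalues at the new puncture (see \S\ref{sub-stab}). In general $\mu$ is
not proper. The following theorem is the main step.

\begin{theorem}\label{th-family}
The sheaves $R^j\mu_!\QQ_X$ are local systems on all of $T_0$.
\end{theorem}

It has the following consequence, which for $SL_n$ follows from
Crawley-Boevey's work \cite{CB} on the Deligne--Simpson problem.

\begin{corollary}\label{co-prod}
Let $G$ be semisimple and let $C_1,\dots,C_n$ be classes whose product is a
dense subset of $G$. Then every semisimple element of $G$ is the semisimple
part of an element of $\overline{C_1}\cdots\overline{C_n}$. In particular, this
product contains all regular semisimple elements.
\end{corollary}

\subsection{Earlier work}
The closest earlier work is \cite{Me}. From it we take the idea of proving the
Lefschetz property cell by cell, the bar notation for $2$-forms, and the
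removal of an auxiliary puncture by Springer theory. Mellit also proves local
constancy over the generic eigenvalues. Related decompositions and Lefschetz
theorems appear in \cite{Su,LS,GL}. Our cells combine Deodhar's decomposition
\cite{De} with the gluing of ideal polygons used by Fock and Goncharov
\cite{FG}, who also relate the symplectic form to $K_2$. Filtered local systems
and their stability are due to Simpson \cite{Si}.

For smooth character varieties of $GL_n$ the full $P=W$ conjecture is proved in
\cite{MS,H}. The singular cases known to us concern $GL_n$ and $SL_n$
\cite{FM,Mau}; see also \cite{DHS}. To our knowledge, neither Theorem
\ref{th-main} for general $G$ nor Theorem \ref{th-family} at nongeneric
eigenvalues was known. We do not use Higgs bundles, and we do not prove $P=W$
itself.

\section{The two-forms}

\subsection{Notation}
Fix $T\subset B\subset G$, let $N$ be the unipotent radical of $B$, and let
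$\fh,\fb,\fn,\fg$ be the Lie algebras of $T,B,N,G$. Let $W$ be the Weyl group
and $\cB$ the variety of Borel subgroups. We write $c\xi$ for ${\rm Ad}_c\xi$
and $c\cdot B'$ for $cB'c^{-1}$. Fix a nondegenerate $\bG$-invariant symmetric
form $\la\,,\ra$ on $\fg$ that is rational and positive definite on the
cocharacters of $T$, such as the trace form of a faithful representation.

For maps $f,f',f_i$ from a smooth variety to $\bG$, put
\[
(f|f')=\tfrac12\la f^{-1}df\wedge df'f'^{-1}\ra,\qquad
(f_1|\cdots|f_m)=\sum_{i=2}^m(f_1\cdots f_{i-1}|f_i).
\]
One has $(f|f')+(ff'|f'')=(f|f'f'')+(f'|f'')$ and $(f|f^{-1})=0$. Constants can
be moved across a bar, and $(f|f')=0$ if $f$ or $f'$ is constant.

A {\it quasi-Hamiltonian space} is a smooth $G$-variety with an invariant
$2$-form $\omega$ and an equivariant map $\Phi$ to $\bG$ such that $d\omega$ is
the pullback of the suitably normalized Cartan $3$-form, and
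\begin{equation}\label{eq-qH}
\iota_\xi\omega=\tfrac12\la\xi,\Phi^{-1}d\Phi+d\Phi\,\Phi^{-1}\ra
\quad(\xi\in\fg),\qquad \ker\omega\cap\ker d\Phi=0 .
\end{equation}
We use the following facts from \cite{AMM}; see \cite{ABM,BY} for the complex
and twisted versions.
\begin{itemize}
\item Every class is quasi-Hamiltonian. So is a product of two components of
$\bG$, with $\Phi=[a,b]$ and $\omega=(a|b|a^{-1}|b^{-1})$.
\item A product of quasi-Hamiltonian spaces is quasi-Hamiltonian, with
$\Phi=\Phi_1\Phi_2$ and $\omega=\omega_1+\omega_2+(\Phi_1|\Phi_2)$.
\item The image of $d\Phi\,\Phi^{-1}$ at $x$ is $\fg_x^\perp$, where $\fg_x$ is
the stabilizer. Where the action is locally free, $\omega$ descends to a
symplectic form on $\Phi^{-1}(1)/G$. The same holds modulo a central torus that
acts trivially.
\end{itemize}
By \eqref{eq-qH}, $\omega$ is nondegenerate at every point of $\Phi^{-1}(1)$.

\subsection{Classes with an invariant Borel subgroup}
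Let $s\in\bG$ normalize $B$ and $T$, and let $T^s$ be its centralizer in $T$.
Set
\[
\widehat C_s=\{(c,B')\in Gs\times\cB:\ c\cdot B'=B'\},\qquad
\tC_s=G\times_{T^sN}sN .
\]
Send $(kyk^{-1},k\cdot B)$, where $y\in sB$, to the $T$-conjugacy class of the
image of $y$ in $sT$. This defines a morphism $\nu$ from $\widehat C_s$ to a
torus of dimension $\dim T^s$, and $\tC_s$ is one of its fibers. Hence
$\Phi:\tC_s\to\bG$, $[k,y]\mapsto kyk^{-1}$, is projective.

By the results of Steinberg and Spaltenstein \cite[Ch.~II]{Sp}, every class lies
in some $\Phi(\tC_s)$, each $\Phi(\tC_s)$ is a finite union of classes $C$, and
\begin{equation}\label{eq-springer}
\dim\Phi^{-1}(c)=\tfrac12(\dim\tC_s-\dim C),\qquad c\in C .
\end{equation}
The untwisted case of the next lemma is in \cite{Bo}; compare \cite{EL}.

\begin{lemma}
The form $(k|y|k^{-1})$ on $G\times sN$ descends to $\tC_s$ and makes it
quasi-Hamiltonian.
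\end{lemma}

\begin{proof}
At $(1,y)$ write tangent vectors as $(\xi,\eta)\in\fg\times\fn$, with
$\eta=dy\,y^{-1}$. Then $d\Phi\,\Phi^{-1}=\xi+\eta-y\xi$, and
\[
2\omega((\xi,\eta),(\xi',\eta'))=\la\xi+y\xi,\eta'\ra+
\la y\xi-y^{-1}\xi-\eta-y^{-1}\eta,\xi'\ra .
\]
Taking $\eta=0$ gives the first equation in \eqref{eq-qH}. On $\ker d\Phi$ the
second term vanishes. Thus $\ker\omega\cap\ker d\Phi$ is given by
$\eta=y\xi-\xi\in\fn$ and $\xi\in\fb$, which is the tangent space of the
$T^sN$-orbit. The formula for $d\omega$ holds because the Cartan $3$-form
vanishes on $sN$.
\end{proof}

A {\it surface space} for $\bG$ is a product
\[
\MM=D_1\times\dots\times D_{2g}\times\tC_{s_1}\times\dots\times\tC_{s_n}
\]
such that $\Phi=\prod[a_i,b_i]\prod c_j$ takes values in $G$, and such that $G$,
the $D_i$ and the $s_j$ generate $\bG$. The last condition can be arranged by
shrinking $\bG$. The form on $\MM$ is
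\begin{equation}\label{eq-omega}
\omega=(a_1|b_1|a_1^{-1}|b_1^{-1}|\cdots|k_n|y_n|k_n^{-1}).
\end{equation}
Let $\MM^{\rm aff}$ be the image of $\MM$ in $\bG^{2g+n}$, which is closed, and
let $Q=\MM^{\rm aff}\git G$. Put
\[
Z=\Phi^{-1}(B),\qquad \mu:Z\to B/N=T,\qquad Z_t=\mu^{-1}(t).
\]
On smooth subvarieties of $Z$ the form $\omega$ is closed, and \eqref{eq-qH}
gives
\begin{equation}\label{eq-moment}
\iota_\xi\omega=\la\xi,d\log\mu\ra,\qquad\xi\in\fb .
\end{equation}
The identity level set of $\MM_t=\MM\times\tC_{t^{-1}}$ is $G\times_BZ_t$, and
the form of $\MM_t$ restricts to $\omega$ on $Z_t$.

Let $A_0$ be the connected center of $\bG$ and $\fz$ its Lie algebra. Since
$A_0$ acts trivially, $\Phi(\MM)$ lies in one coset of the connected subgroup
with Lie algebra $\fz^\perp$. Let $T_0$ be the intersection of this coset with
$T$. It is a $W$-stable coset of a subtorus, and $\mu(Z)\subset T_0$.

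\subsection{Fixed loci}\label{sub-fixed}
Let $\cA$ be the finite set of fixed spaces in $\fh$ of subgroups of
$N_\bG(T)/T$. It is $W$-stable, and $\fz$ is its smallest element.

Let $A\subset T$ be a subtorus, with centralizer $L$ in $G$. Then $D_i^A$ is
empty or a coset of $L$. Each component of $\cB^A$ is $L\dot w\cdot B$ with
$(\dot w\cdot B)\cap L=B\cap L$. The part of $\tC_s^A$ over it is empty or is the
space $\tC_{\dot ws\dot w^{-1}}$ for $L$. So every component $\MM'$ of $\MM^A$
is a surface space for a group with identity component $L$, with Borel subgroup
$B\cap L$ and with the restricted $\omega$ and $\Phi$.

We mark the objects attached to $\MM'$ by a prime. The space $\fz'$ belongs to
$\cA$, contains ${\rm Lie}\,A$, and acts trivially on $\MM'$. If $\fz'\ne\fz$,
then $L\neq G$. It follows that the stabilizer in $\fh$ of any point of $\MM$
belongs to $\cA$. The same holds for $\MM^{\rm aff}$, since fixed points of a
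torus lift to $\MM$.

\subsection{Two properties of $\omega$}
Let $F\supset\CC$ be an algebraically closed field of finite transcendence
degree. An $F$-point $x$ pulls $\omega$ back to an element
$\omega(x)\in\Omega^2_{F/\CC}$. Let $\Olog$ be the $\CC$-span of the forms
$d\log f\wedge d\log f'$ with $f,f'\in F^\times$.

\begin{lemma}\label{le-log}
There is a map $\epsilon:\bG(F)\to\Omega^2_{F/\CC}/\Olog$, vanishing on
$\bG(\CC)$ and on $B'(F)$ for every Borel subgroup $B'\supset T$, such that
\[
(f_1|\cdots|f_m)\equiv\epsilon(f_1\cdots f_m)-\textstyle\sum\epsilon(f_i)
\pmod{\Olog}.
\]
Consequently $\omega(x)\in\Olog$ for every $x\in Z(F)$.
\end{lemma}

\begin{proof}
Assume first that $\bG=G$ is semisimple and simply connected. The cocycle
$(f|f')$ defines a central extension of $G(F)$ by $\Omega^2_{F/\CC}/\Olog$. Its
section $f\mapsto\tilde f=(f,0)$ is multiplicative on each $B'(F)$ and on
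products with constants. For the root elements $x_\alpha(u)$, the product
$\tilde x_\alpha(u)\tilde x_{-\alpha}(-u^{-1})\tilde x_\alpha(u)$ equals
$\tilde w_\alpha(u)$, because $2$-forms in one variable vanish. Also
$w_\alpha(u)=h_\alpha(u)w_\alpha(1)$.

Hence the $\tilde x_\alpha(u)$ satisfy Steinberg's defining relations for $G(F)$
\cite[\S6]{St}: additivity, the commutator relations for nonopposite roots, the
formula for conjugation by $w_\alpha(u)$, and multiplicativity of $h_\alpha$.
They therefore define a splitting $f\mapsto(f,\epsilon(f))$. As $G(F)$ and
$G(\CC)$ are perfect, $\epsilon$ is unique and vanishes on $G(\CC)$. By
uniqueness it is invariant under automorphisms over $\CC$ that preserve the form.

In general, $\epsilon$ thus descends to the derived group $G_{\rm der}$. Put
$\epsilon(fzc)=\epsilon(f)$ for $f\in G_{\rm der}(F)$, $z$ central in $G(F)$,
and $c\in\bG(\CC)$. This is well defined, since $f$ is unique up to a constant.
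It has the required property, since $(fz|f'z')=(f|f')+(z|z')$ and
$(z|z')\in\Olog$.

Finally $\epsilon(f^{-1})=-\epsilon(f)$, so \eqref{eq-omega} gives
$\omega(x)\equiv\epsilon(\Phi(x))-\sum\epsilon(y_j)=0$ on $Z(F)$.
\end{proof}

\begin{lemma}\label{le-indep}
1) For $x\in\tC_s(F)$, the form $\omega(x)$ depends only on $\Phi(x)$.

2) For $t\in T(\CC)$ and $x\in Z_t(F)$, it depends only on the image of $x$ in
$Q(F)$.
\end{lemma}

\begin{proof}
1) Suppose $kyk^{-1}=k'y'k'^{-1}$. By the Bruhat decomposition we may choose the
representatives so that $k'=kh\dot w$ with $h\in T(F)$. Then
$h^{-1}yh=\dot wy'\dot w^{-1}$. Since $N\dot wN\dot w^{-1}\cap N_G(T)=\{1\}$, we
get $h^{-1}sh=\dot ws\dot w^{-1}$. This equation is defined over $\CC$, so
$h\in T^s(F)T(\CC)$. Changing $(k,y)$ once more, we may assume that $k^{-1}k'$ is
constant. Then $(k|y|k^{-1})=(k'|y'|k'^{-1})$.

2) Work on the identity level set of $\MM_t$. By \eqref{eq-qH}, the value of
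the form is unchanged under $G(F)$. It is also unchanged when $x$ is replaced by
a limit $\lim_{z\to0}\lambda(z)x$: the pullback by $z\mapsto\lambda(z)x$ equals
$\omega(x)$ for $z\ne0$, hence everywhere. By the Hilbert--Mumford theorem,
these operations carry two points with the same image in $Q(F)$ to points with
the same image in $\MM^{\rm aff}(F)$. Now apply 1).
\end{proof}

\section{Cell decompositions}

\subsection{Configurations of Borel subgroups}
A {\it cell} is a variety $S\cong(\CC^\times)^e\times\CC^f$. We put
$\wt S=e+2f$. The projection $S\to\TT_S=(\CC^\times)^e$ is determined by the
units of $S$, and a connected group acting on $S$ acts on $\TT_S$ by
translations. A {\it paving} is a finite partition into locally closed
subvarieties that comes from a filtration by closed subsets. Let
$\pos(B_1,B_2)\in W$ denote relative position. An element of $\bG$ changes
$\pos$ by a length-preserving automorphism of $W$ that depends only on its
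component.

\begin{lemma}\label{le-moves}
Let $S$ be a cell, and let $B_1,B_2:S\to\cB$ be in constant relative
position $v$.

1) The variety of pairs $(x,B_3)$ with $\pos(B_2(x),B_3)=u$ and
$\pos(B_1(x),B_3)=v'$ is paved by cells of weight $\wt S+l(u)+l(v')-l(v)$.

2) Let $B_1',B_2':S\to\cB$ also be in constant relative position, and fix a
component of $\bG$. The variety of pairs $(x,c)$, where $c$ lies in this
component and carries $(B_1(x),B_2(x))$ to $(B'_1(x),B'_2(x))$, is empty or a
cell of weight $\wt S+\dim G-2l(v)$.

3) The components of a fiber of a morphism from $S$ to an $r$-dimensional torus
are cells of weight at least $\wt S-r$.
\end{lemma}

\begin{proof}
The stabilizer of a pair in position $v$ is a connected solvable group, and it
is a cell of weight $\dim G-2l(v)$. Torsors under this group over a cell are
trivial. This proves 2), and in 1) it allows us to assume that $(B_1,B_2)$ is
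constant.

By induction along a reduced word it suffices to prove 1) for a simple
reflection $u$. Then $B_3$ ranges over an affine line. If $vu>v$, the whole line
has $v'=vu$. If $vu<v$, one point has $v'=vu$ and the others have $v'=v$. The
weight grows by $2$, $0$ and $1$ respectively.

Part 3) holds because the morphism factors through a translate of a homomorphism
on $\TT_S$.
\end{proof}

\subsection{The cells in $Z$}
For a $B$-stable cell $S\subset Z$, let $\fa_S\subset\fh$ be the subalgebra that
acts trivially on $\TT_S$.

\begin{proposition}\label{pr-cells}
The variety $Z$ has a paving by $B$-stable cells $S$ with the following
properties.

1) The double cosets $Ba_iB$, $Bb_iB$, $Bc_jB$ are constant on $S$, and
$\wt S=\dim\MM$.

2) The image $\mu(S)$ is a coset of the subtorus with Lie algebra $\fa_S^\perp$,
and $S\to\mu(S)$ is a fiber bundle. Some point of $S$ is fixed by $\fa_S$, and
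$\fa_S\in\cA$.

3) On each component $S_t$ of $S\cap Z_t$, the form $\omega$ is the pullback of
an invariant symplectic form on the torus $\TT_{S_t}/T$.
\end{proposition}

\begin{proof}
Write $\Phi=x_1\cdots x_m$, where the $x_l$ are the $m=4g+n$ letters
$a_1,b_1,a_1^{-1},b_1^{-1},\dots,c_n$. Put $g_l=x_1\cdots x_l$ and
$B_l=g_l\cdot B$. The condition $\Phi\in B$ says that $B_m=B_0$, so the $B_l$
form a closed polygon. When $x_l=c_j$, attach to the side $(B_{l-1},B_l)$ the
apex $B_l'$ obtained by applying $g_{l-1}$ to the Borel subgroup chosen for
$c_j$.

We recover the point from this configuration and from side pairings. For a
handle $(a,b)$ at the start of the word, let $\alpha=aba^{-1}$ and
$\beta=\alpha a^{-1}\alpha^{-1}$. These freely generate the same group as $a,b$,
with $a=\alpha^{-1}\beta^{-1}\alpha$. The four equations $B_l=g_l\cdot B_0$,
$1\le l\le4$, are equivalent to
\[
\alpha\cdot(B_0,B_1)=(B_3,B_2),\qquad\beta\cdot(B_1,B_2)=(B_4,B_3).
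\]
For later handles, conjugate by the preceding $g_l$. For $x_l=c_j$, the pairing
$g_{l-1}c_jg_{l-1}^{-1}$ carries $(B_{l-1},B'_l)$ to $(B_l,B_l')$. Replace each
$\tC_{s_j}$ by $\widehat C_{s_j}$ for the moment. Then a point of $\Phi^{-1}(B)$
is the same as a configuration with $B_0=B_m=B$ together with $2g+n$ such
pairings in prescribed components.

Fix all $w_l=\pos(B_{l-1},B_l)$ and $u_l=\pos(B_l,B'_l)$, and apply Lemma
\ref{le-moves}. Build the polygon vertex by vertex, recording positions relative
to $B_0$. This gives cells of weight $\sum l(w_l)$. Each apex adds
$2l(u_l)-l(w_l)$. The total is now the sum of the lengths of all paired sides.
Each pairing adds $\dim G$ minus the lengths of its two sides, so we obtain
cells of weight $(2g+n)\dim G$. Fixing the maps $\nu$ gives a paving of $Z$ by
$B$-stable cells $S\cong(\CC^\times)^e\times\CC^f$ with
\begin{equation}\label{eq-lower}
e+2f\ge\dim\MM .
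\end{equation}
The double cosets are determined by the $w_l$.

By Lemma \ref{le-log}, the regular form $\omega|_S$ has at most logarithmic poles
on $(\mathbb P^1)^{e+f}$, as this can be checked after a finite extension. It is
therefore pulled back from an invariant form on $\TT_S$. Let
$\rho=\dim\fh/\fa_S$ and $\rho'=\dim\mu(S)$. By \eqref{eq-moment}, $\fa_S$ is
orthogonal to the image of $d\log\mu|_S$, so $\rho'\le\rho$.

The subvariety $G\times_BS_t$ of $\MM_t$ has dimension $\dim N+e-\rho'+f$. The
form of $\MM_t$ is nondegenerate at its points, so the kernel of the restricted
form has dimension at most the codimension. This kernel contains the $G$-orbit
directions and the directions of $\CC^f$. Since $\dim\MM_t=\dim\MM+2\dim N$, we
get
\[
\dim N+\rho+f\le\dim\MM+\dim N-e+\rho'-f .
\]
Together with \eqref{eq-lower} and $\rho'\le\rho$, this forces equality
everywhere. That proves 1), 3), and the first sentence of 2). Finally, the torus
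with Lie algebra $\fa_S$ acts on each fiber $\CC^f$, so it has a fixed point
there. The stabilizer of that point in $\fh$ is $\fa_S$.
\end{proof}

\section{The Lefschetz property and semismall maps}

By an {\it orbifold} we mean a variety that is the quotient of a smooth variety
by a proper action of a linear algebraic group. Forms on it are basic forms
upstairs. It is a rational homology manifold. The first lemma is essentially in
\cite{Me}.

\begin{lemma}\label{le-glue}
1) If $Y$ is paved by varieties whose $H_c^*$ is Lefschetz of center $d$ for the
restrictions of $\varpi\in H^2(Y)$, then so is $H_c^*(Y)$.

2) Let $Y$ be an orbifold with a morphism to a torus $\TT$ that induces an
isomorphism on cohomology. For the pullback of an invariant symplectic form on
$\TT$, $H^*_c(Y)$ is Lefschetz of center $2\dim Y-\dim\TT$.
\end{lemma}

\begin{proof}
1) Use the long exact sequences, the exactness of $\gr$, and the five lemma.
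2) The group $H^j(\TT)=\bigwedge^jH^1(\TT)$ has type $(j,j)$, so $H^*(\TT)$ is
Lefschetz of center $\dim\TT$ by linear algebra. Apply Poincar\'e duality on $Y$.
\end{proof}

Let $X$ be an orbifold of pure dimension $D$. A projective morphism $p:X\to Y$
is {\it semismall} if $\dim X\times_YX\le D$. An irreducible closed subset
$M\subset Y$ is {\it relevant} if the fiber over its general point has dimension
$r=\frac12(D-\dim M)$. By the decomposition theorem \cite{BM,Sa}, $Rp_*\QQ[D]$
is then a semisimple perverse sheaf, and its simple summands have relevant
supports. For every relevant $M$, the Hodge module $IC_M(-r)$ is a summand,
because the corresponding local system is a permutation representation.

\begin{proposition}\label{pr-descent}
Let $p:X\to Y$ be semismall, and let $\sigma$ be a symplectic form on $X$ for
which $H_c^*(X)$ is Lefschetz of center $D$. Let $M$ be relevant, and let $F$ be
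an algebraic closure of $\CC(M)$. Suppose that $\sigma(x)$ is one and the same
element $\omega_M\in\Olog$ for all $x\in X(F)$ over the generic point of $M$.
Then $\omega_M$ is a rational form on $M$, and the conclusion of Theorem
\ref{th-main} holds for $M$.
\end{proposition}

\begin{proof}
The form $\omega_M$ is Galois invariant, so it is defined over $\CC(M)$.

For a variety $V$, let $I(V)\cong\gr_4H^2(V)$ be the $(2,2)$ part of Deligne's
functorial splitting of $H^2(V)$. It vanishes if $V$ is projective, and it
contains $[d\log f\wedge d\log f']$ for units $f,f'$. If $U\subset V$ is smooth,
open and dense, then $I(V)\to I(U)$ is injective. Indeed, a smooth proper
hypercovering shows that the kernel of pullback to a resolution has weights at
most $2$. The kernel of the further restriction to $U$ is spanned by divisor
classes.

Let $X\xrightarrow{q}X_1\to Y$ be the Stein factorization. Then $q$ is birational
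and semismall. The variety $X$ has rational singularities and trivial canonical
sheaf, so $R^1q_*\cO_X=0$ by Grauert--Riemenschneider vanishing. The exponential
sequence gives $R^1q_*\CC=0$. The component of $[\sigma]$ in $I(X)$ vanishes on
the projective fibers of $q$. By the Leray spectral sequence it is the pullback
of some $\varpi_1\in I(X_1)$. It acts on $\gr H_c^*(X)$ as $[\sigma]$ does.

Choose $M_1\subset X_1$ relevant for $q$ and mapping onto $M$. Then
$IH_c^*(M_1)(-r)$ is, up to a shift, a direct summand of $H_c^*(X)$, compatibly
with $\varpi_1$. So $IH_c^*(M_1)$ is Lefschetz of center $D-2r=\dim M$.

Let $M_2\to M_1^\nu$ be a finite normal cover that is Galois over $M^\nu$. If it
is large enough, the hypothesis shows that, on a dense open $U\subset M_2$, the
class $[\sigma]$ pulls back to $[\omega_M]\in I(U)$. Hence so does $\varpi_1$.
By injectivity of $I(M_2)\to I(U)$, the pullback of $\varpi_1$ to $M_2$ is Galois
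invariant. So it comes from a class $\varpi\in H^2(M^\nu)$. Since
$H^2(M_1^\nu)\to H^2(M_2)$ is injective, $\varpi$ and $\varpi_1$ agree on
$M_1^\nu$.

Finally, $IC_{M^\nu}$ is a summand of the direct image of $IC_{M_1^\nu}$. This
proves the assertion for $IH^*_c(M)$, and Poincar\'e duality gives it for
$IH^*(M)$.
\end{proof}

\section{The symplectic leaves of $\pi_\theta$}

\subsection{The symplectic form}
Let $G$ be semisimple, with the Killing form. Changing $\theta$ by
${\rm Ad}_h$, $h\in T$, changes $\pi_\theta$ by a right translation
\cite[\S2.2]{Lu}. So we may assume that $\theta$ has finite order. We identify
$G$ with $G\theta\subset\bG=G\rtimes\la\theta\ra$.

We recall some facts from \cite[\S\S2--3]{Lu}. Let $G^*\subset B\times B_-$
consist of the pairs with mutually inverse images in $T$. Its Lie algebra
$\fg^*$ and the diagonal are complementary Lagrangian subalgebras of
$\fg\oplus\fg$ for the form $\la\xi,\xi'\ra-\la\eta,\eta'\ra$. The group $G^*$
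acts on $G\theta$ by $c\mapsto b_+cb_-^{-1}$. Its orbits $\cO$ in $Bw\theta B_-$
are transversal to all classes, and they are the fibers of a morphism to a torus
of dimension $\dim\ker(1+w\theta)$. The symplectic leaves are the components of
the intersections $C\cap\cO$.

Trivialize tangent spaces on the right. At a point $c$, and for
$u=(\xi,\eta)\in\fg\oplus\fg$, define the vector $\kappa u=\xi-c\eta$ and the
covector $\alpha_u=\frac12\la\xi+c\eta,\cdot\ra$. Then
\begin{equation}\label{eq-alpha}
\alpha_u(\kappa u')+\alpha_{u'}(\kappa u)=\la u,u'\ra .
\end{equation}
So $\omega_\cO(\kappa u,\cdot)=\alpha_u$, $u\in\fg^*$, defines a $2$-form on
$\cO$. For fixed $c_0\in\cO$, its pullback to $G^*$ is $(b_+|c_0|b_-^{-1})$:
both forms equal $\frac12(\la c\eta,\xi'\ra-\la\xi,c\eta'\ra)$. Equation
\eqref{eq-qH} reads $\iota_\zeta\omega=\Phi^*\alpha_{(\zeta,\zeta)}$. The next
lemma is an instance of the standard relation between quasi-Hamiltonian and
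Poisson--Lie moment maps \cite{AMM,ABM}.

\begin{lemma}\label{le-leaf}
The form $\sigma=\omega-\Phi^*\omega_\cO$ is symplectic on
$X_\cO=\Phi^{-1}(\cO)\subset\tC_s$. The same formula on $C\cap\cO$ gives, up to
sign, the symplectic form of $\pi_\theta$.
\end{lemma}

\begin{proof}
By Lemma \ref{le-log}, $\sigma(x)\equiv\epsilon(\Phi(x))-\epsilon(\Phi(x))=0$.
Thus $\sigma$ takes values in $\Olog$, and it is closed.

Let $v\in\ker\sigma$, and write $d\Phi(v)=\kappa u$ with $u\in\fg^*$. By
transversality, $\iota_v\omega-\Phi^*\alpha_u$ is the pullback of a conormal
vector to $\cO$. By \eqref{eq-alpha} and a dimension count, the conormal vectors
are the $\alpha_{u_0}$ with $u_0\in\fg^*\cap\ker\kappa$. So we can choose $u$
with $\iota_v\omega=\Phi^*\alpha_u$. Evaluating on $\zeta\in\fg$ and using
\eqref{eq-alpha} gives $\la u,(\zeta,\zeta)\ra=0$. Hence $u=0$, and $v=0$ by
\eqref{eq-qH}.

Any covector at $c$ is $\alpha_u$ with $\kappa u=0$. Write $u=u_1-u_2$ with
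$u_1$ diagonal and $u_2\in\fg^*$. By definition $\pi_\theta$ is the image under
$\kappa$ of the $r$-matrix of this splitting, so it sends $\alpha_u$ to $\pm v$,
where $v=\kappa u_1=\kappa u_2$. On $C\cap\cO$ we have
$\iota_v\sigma=\alpha_{u_1}-\alpha_{u_2}=\alpha_u$.
\end{proof}

\subsection{Proof of Theorem \ref{th-leaves}}
Choose $s$ with $C\subset\Phi(\tC_s)$, and let $\cO$ contain the leaf. Consider
the pairs $(c,B')\in\widehat C_s$ with $c\in Bw\theta B_-$, that is, with
$\pos(B,c\cdot B_-)=ww_0$. Fix $u=\pos(B_-,B')$ and $v=\pos(B,B')$. Choose
successively $B'$, then $B''=c\cdot B_-$, and then $c$, which carries $(B',B_-)$
to $(B',B'')$. By Lemma \ref{le-moves}, these choices contribute the weights
\[
l(u)+l(v)-l(w_0),\qquad l(ww_0)+l(u)-l(v),\qquad\dim G-2l(u).
\]
Their sum is $\dim G-l(w)$. Fixing $\nu$ and $\cO$, we pave $X_\cO$ by cells
$S\cong(\CC^\times)^e\times\CC^f$ with
\[
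e+2f\ge\dim\tC_s-l(w)-\dim\ker(1+w\theta)=\dim X_\cO .
\]

As in Proposition \ref{pr-cells}, $\sigma|_S$ comes from an invariant form on
$\TT_S$. Its kernel has dimension at least $f$ and at most
$\dim X_\cO-e-f\le f$. So $e+2f=\dim X_\cO$, and the form on $\TT_S$ is
symplectic. By Lemma \ref{le-glue}, $H^*_c(X_\cO)$ is Lefschetz of center
$\dim X_\cO$.

By \eqref{eq-rank} and \eqref{eq-springer}, the map $X_\cO\to\cO$ is semismall
and $M$ is relevant. Write the generic point of $M$ as $kc_1k^{-1}$ with $c_1$
constant. By Lemma \ref{le-indep} 1), we can compute $\omega$ on the translate
by $k$ of a constant lift of $c_1$, and there it equals the form of $C$. Now
Lemma \ref{le-leaf} and Proposition \ref{pr-descent} give the theorem.\qed

\begin{example}
By \cite[\S7]{Lu}, the Drinfeld double $G\times G$ is Poisson isomorphic to
$(G\times G,\pi_\theta)$ with $\theta$ the flip. Its $T$-leaves are the sets
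\[
G_C^{u,v}=\{(k_1,k_2)\in BuB\times B_-vB_-:\ k_1k_2^{-1}\in C\}.
\]
If $C$ is semisimple, it follows that every symplectic leaf in $G^{u,v}_C$ has
Lefschetz cohomology of center $\dim C+l(u)+l(v)+{\rm rank}(1-uv^{-1})$.
\end{example}

\section{The stable family}

\subsection{Stability}\label{sub-stab}
Let $\MM$ be a surface space. For $\delta\in\fh_\QQ$ and $\fa\in\cA$, let
$\delta_\fa$ be the orthogonal projection of $\delta$ to $\fa$. Fix a regular
dominant $\delta\in\fh_\QQ$, orthogonal to $\fz$, such that
\begin{equation}\label{eq-generic}
\fa\longmapsto\delta_\fa\quad\text{is injective on }\cA .
\end{equation}
For a fixed component $\MM'$ as in \S\ref{sub-fixed} we use
$\delta'=\delta-\delta_{\fz'}$, which has the same properties. We identify
rational cocharacters of $T$ with elements of $\fh_\QQ$.

Call $x\in Z$ {\it unstable} if $\lim_{z\to0}\lambda(z)bx$ exists for some
$b\in B$ and some $\lambda\in\fh_\QQ$ with $\la\lambda,\delta\ra>0$. This is the
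Hilbert--Mumford criterion for the image of $(x,B)$ in $\MM^{\rm aff}\times\cB$,
linearized by a multiple of $\delta$. The stabilizer in $\fh$ of a semistable
point over $B$ is orthogonal to $\delta$, so it equals $\fz$ by
\eqref{eq-generic}. Hence all semistable points are stable for $G/A_0$.

Let $Z^{\rm st}\subset Z$ be the stable locus, and put
\[
X=Z^{\rm st}/B=(G\times_BZ^{\rm st})/G .
\]
By geometric invariant theory, $B/A_0$ acts properly on $Z^{\rm st}$, and the
natural map $p:X\to Q\times T_0$ is projective. For $x\in Z^{\rm st}$ we have
$\fg_x^\perp+\fn=(\fg_x\cap\fb)^\perp=\fz^\perp$, so $\mu:Z^{\rm st}\to T_0$ is
smooth. We also write $\mu$ for the map $X\to T_0$. By reduction of $\MM_t$, each
fiber $X_t$ is an orbifold with a symplectic form $\omega_t$, of pure dimension
\[
D=\dim\MM+2\dim N-2\dim(G/A_0).
\]

\subsection{The unstable locus}\label{sub-unstable}
For $\lambda\in\fh_\QQ$, let $P_\lambda=LU$ be the associated parabolic subgroup
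of $G$. For a component $\MM'$ of $\MM^\lambda$, put
\[
Y(\MM')=\{x\in Z:\ \textstyle\lim_{z\to0}\lambda(z)x\in Z'^{\,\rm st}\}.
\]
We use the Kempf--Kirwan--Ness stratification \cite{Ke,Ki} of
$\MM^{\rm aff}\times\cB$; see \cite[\S2.1]{HL} for varieties that are projective
over an affine variety. Pulled back to $Z$, it reads as follows.
\begin{itemize}
\item An unstable $x$ has a unique destabilizing $\lambda\in\fh_\QQ$ that
maximizes $\la\lambda,\delta\ra/|\lambda|$ and satisfies
$\la\lambda,\delta\ra=|\lambda|^2$. This defines finitely many strata
$Z^{[\lambda]}$. The boundary of $Z^{[\lambda]}$ lies in strata with larger
$|\lambda|$.
\item One has $Z^{[\lambda]}=B\times_{B\cap P_\lambda}\bigsqcup Y(\MM')$, where
$\MM'$ runs over the components of $\MM^\lambda$ with $\delta_{\fz'}=\lambda$.
The stabilizer in $B$ of a point of such a $Y(\MM')$ lies in $P_\lambda$.
\end{itemize}
For the second statement, recall that $\lambda$ is optimal exactly when the
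limit is $L$-semistable for $\delta-\lambda$. Since $\fz'$ acts trivially on
$\MM'$, this forces $\lambda=\delta_{\fz'}$. The sets $B\cdot Y(\MM')$ pave
$Z^{[\lambda]}$, because the $Y(\MM')$ are distinguished by $P_\lambda$-orbits
in $\cB^n$.

\begin{lemma}\label{le-affine}
If $\lambda=\delta_{\fz'}\ne0$, the limit map $Y(\MM')\to Z'^{\,\rm st}$ is
smooth, and its fibers are affine spaces of constant dimension.
\end{lemma}

\begin{proof}
By the Bia\l ynicki-Birula theorem, the attracting set of $\MM'$ in $\MM$ is a
bundle of affine spaces over $\MM'$. Over $y\in Z'^{\,\rm st}$, the set
$Y(\MM')$ is the fiber over the identity coset of the $\lambda$-equivariant map
\[
x\longmapsto\Phi(x)\Phi(y)^{-1}\in U/(U\cap N).
\]
The cokernel of its differential at $y$ is the positive weight part of
$\fg/(\fg_y^\perp+\fb)$. This is dual to the negative weight part of
$\fg_y\cap\fn$, which vanishes because the stabilizer of $y$ in $B$ lies in
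$P_\lambda$. By contraction, the map is a submersion everywhere. So the limit
map is smooth. Its fibers are smooth affine varieties contracted to a point by
$\CC^\times$, and hence are affine spaces.
\end{proof}

Each $\mu(Y(\MM'))$ lies in a proper subcoset of $T_0$. Choose a $W$-stable
dense open set $T^\circ\subset T_0$ of regular elements which avoids these
cosets, and which avoids the cosets $\mu(S)$ with $\fa_S\neq\fz$. All points of
$Z$ over $T^\circ$ are stable.

\begin{lemma}\label{le-W}
The maps $X_t\to Q$ and $p:X\to Q\times T_0$ are semismall, and
$w^*R\mu_!\CC_X\cong R\mu_!\CC_X$ for every $w\in W$.
\end{lemma}

\begin{proof}
By Lemma \ref{le-indep} 2), $X_t\times_QX_t$ is isotropic in $X_t\times X_t$ for
the form $(\omega_t,-\omega_t)$. So it has dimension at most $D$. Therefore both
maps are semismall, and every relevant subvariety for $p$ dominates $T_0$. It
follows that $Rp_*\CC[\dim X]$ is the intermediate extension of its restriction
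to $Q\times T^\circ$. Over $T^\circ$ we have $X=\Phi^{-1}(T^\circ)/T$, on which
$W$ acts compatibly with its action on $Q\times T^\circ$. Hence
$w^*Rp_*\CC\cong Rp_*\CC$. Now push forward to $T_0$.
\end{proof}

\subsection{Proof of Theorem \ref{th-family}}
We use the singular support $\SSupp$ of constructible complexes on $T$
\cite[Ch.~V, VIII]{KS}. It is a closed Lagrangian subvariety of
$T^*T=T\times\fh$. In a distinguished triangle, the singular support of each
term lies in the union of the other two. A complex supported on a smooth closed
subvariety has locally constant cohomology on it if and only if its singular
support lies in the conormal bundle.

For $Y\subset Z$ locally closed, put $\cK(Y)=R\mu_!\CC_Y$. Say that $Y$ has
{\it type} $\fa$ if $\cK(Y)$ is supported on a coset $T'$ of the subtorus with
Lie algebra $\fa^\perp$ and has locally constant cohomology there. In that case
$\SSupp\cK(Y)\subset T'\times\fa$. By Proposition \ref{pr-cells}, a cell $S$ has
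type $\fa_S$.

\smallskip
{\it Step 1: $\SSupp\cK(Z^{\rm st})=\SSupp R\mu_!\CC_X$.}
Let $q:Z^{\rm st}\to X$ be the quotient map. The group $B/A_0$ is connected and
acts properly with finite stabilizers. So the cohomology sheaves of $Rq_!\CC$
are constant, with stalk $H_c^*(B/A_0)$. Take one of the functors
$\mathcal F\mapsto(R\Gamma_{\{\phi\ge0\}}\mathcal F)_t$ that define $\SSupp$,
and let $V$ be the cohomology of its value on $R\mu_!\CC_X$. Its value on
$\cK(Z^{\rm st})$ is the limit of a bounded spectral sequence with
$E_2=V\otimes H_c^*(B/A_0)$. If $V\neq0$, the term of top bidegree survives. So
the two values vanish simultaneously.

It thus suffices to prove that $Z^{\rm st}$ has type $\fz$. We argue by
induction on $\dim G$. By Lemma \ref{le-W}, $\SSupp\cK(Z^{\rm st})$ is
$W$-stable.

\smallskip
{\it Step 2: the possible components.}
A piece $B\cdot Y(\MM')$ of an unstable stratum is the product of $Y(\MM')$ and
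an affine space, and $\mu$ factors through its map to $Z'^{\,\rm st}$. By
induction and Lemma \ref{le-affine}, it has type $\fz'$. Hence both $Z$ and
$Z\setminus Z^{\rm st}$ are paved by sets with types in $\cA$. Every irreducible
component of $\SSupp\cK(Z^{\rm st})$ is therefore a conormal bundle
$\Lambda=T'\times\fa$ with $\fa\in\cA$.

Suppose that $\fa\ne\fz$. Replace $\Lambda$ by a $W$-translate for which
$|\delta_\fa|$ is maximal, and put $\lambda=\delta_\fa$. Then $\lambda\neq0$ by
\eqref{eq-generic}. Moreover $\lambda$ is dominant. Otherwise
$\la w\lambda,\delta\ra>\la\lambda,\delta\ra=|\lambda|^2$ for some $w$, which
gives $|\delta_{w\fa}|>|\lambda|$. Thus $B\subset P_\lambda$.

Call $Y$ {\it negligible} if $\Lambda\not\subset\SSupp\cK(Y)$. A set whose type
differs from $\fa$ is negligible. If two among a set, a closed subset and its
complement are negligible, so is the third. We show that $Z^{\rm st}$ is
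negligible, which is a contradiction.

Let $Z^+\subset Z$ be the closed set where $\lim_{z\to0}\lambda(z)x$ exists. It
is defined by the condition that all $a_i,b_i,c_j$ lie in the subgroup of $\bG$
of elements with a limit under $\lambda$. This subgroup contains $B$.

\smallskip
{\it Step 3: $Z\setminus Z^+$ is negligible.}
By Proposition \ref{pr-cells} 1), $Z^+$ is a union of cells. A cell with
$\fa_S=\fa$ contains a point fixed by $\lambda$, so it lies in $Z^+$. Thus
$Z\setminus Z^+$ is paved by cells of other types.

\smallskip
{\it Step 4: $Z^+\setminus Z^{[\lambda]}$ is negligible.}
Since $U\subset N$, the set $Z^+$ is paved by the full Bia\l ynicki-Birula
bundles over the varieties $Z'$, where $\MM'$ runs over the components of
$\MM^\lambda$. By induction and Step 2 for $\MM'$, each $Z'$ is paved by
$Z'^{\,\rm st}$, of type $\fz'$, and by unstable pieces whose types strictly
contain $\fz'$. The preimages of these pieces in $Z^+$ have the same types.

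Suppose that one of these types is $\fa$. Then $\lambda\in\fz'\subset\fa$, so
$\delta_{\fz'}=\lambda=\delta_\fa$, and $\fz'=\fa$ by \eqref{eq-generic}. So the
pieces of type $\fa$ are exactly the sets $Y(\MM')$ with $\fz'=\fa$. As
$B\subset P_\lambda$, their union is $Z^{[\lambda]}$.

\smallskip
{\it Step 5: conclusion.}
Every stratum other than $Z^{[\lambda]}$ is paved by sets of types $\fz'$ with
$\delta_{\fz'}\neq\lambda$, so it is negligible. Let $Z^>$ be the closed union
of the strata $Z^{[\lambda']}$ with $|\lambda'|>|\lambda|$. By optimality,
$Z^+\cap Z^>=Z^+\setminus Z^{[\lambda]}$. By Step 4, $Z^>\setminus Z^+$ is
therefore negligible.

Now $Z\setminus Z^+$ is paved by the open set $Z^{\rm st}$, the strata
$Z^{[\lambda']}$ with $|\lambda'|\le|\lambda|$ and $\lambda'\ne\lambda$, and
$Z^>\setminus Z^+$. By Step 3, $Z^{\rm st}$ is negligible.\qed

\section{Character varieties}

\subsection{The fibers of the stable family}

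\begin{proposition}\label{pr-fibers}
For every $t\in T_0$, $H_c^*(X_t)$ is Lefschetz of center $D$ for $[\omega_t]$.
\end{proposition}

\begin{proof}
First let $t\in T^\circ$, and put $\rho=\dim T_0$. Then $X_t$ is paved by the
orbifolds $S_t/B$, where $S\cong(\CC^\times)^e\times\CC^f$ has $\fa_S=\fz$.
Stabilizers in $B/A_0$ are finite, so
\[
H^*(S_t/B)=H^*_{B/A_0}(S_t)=H^*_{T/A_0}(\TT_{S_t})=H^*(\TT_{S_t}/T).
\]
By Proposition \ref{pr-cells} and Lemma \ref{le-glue} 2), $H_c^*(S_t/B)$ is
Lefschetz of center
\[
2(e+f-2\rho-\dim N)-(e-2\rho)=\dim\MM-2\rho-2\dim N=D .
\]
Lemma \ref{le-glue} 1) gives the assertion for $t\in T^\circ$.

By Theorem \ref{th-family} and \cite{Sa}, the sheaves $R^j\mu_!\QQ_X$ underlie
variations of mixed Hodge structure on $T_0$. So the weight filtration is flat
and the Hodge numbers are constant.

Over a small ball $\Delta$ around any $t_0\in T_0$, put $\ell=\log(\mu/t_0)$.
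Choose a $C^\infty$ connection form $\vartheta$ for the action of $B/A_0$ on
$Z^{\rm st}$. By \eqref{eq-moment}, the closed form
$\omega+d\la\ell,\vartheta\ra$ is basic. It defines a morphism of local systems
$R^j\mu_!\CC_X\to R^{j+2}\mu_!\CC_X$ on $\Delta$. Its class on $X_t$ differs
from $[\omega_t]$ by $\la\ell(t),[d\vartheta]\ra$. This difference is a
combination of Chern classes of algebraic line bundles, so it has weight $2$.
Hence the maps $[\omega_t]:\gr_kH_c^j(X_t)\to\gr_{k+4}H_c^{j+2}(X_t)$ are flat
on $\Delta$. Since $\Delta$ meets $T^\circ$, the assertion holds at $t_0$.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}}\label{sub-main}
Choose $s_j$ with $C_j\subset\Phi(\tC_{s_j})$, so that $\cM\subset Q$. Represent
a point of $M$ by $x\in\MM^{\rm aff}$ with closed orbit, such that a maximal
torus $A$ of its stabilizer lies in $T$. Lift $x$ to a component $\MM'$ of
$\MM^A$, and let $L$ be the centralizer of $A$ in $G$. Then the $L$-orbit of $x$
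is closed, its stabilizer in $L/A$ is finite, and $A_0'=A$. Let $C_j'$ be the
$L$-classes of the entries $c_j$ of $x$.

There are finitely many possibilities for $A$, $\MM'$ and the $C_j'$, since the
components of the $A$-fixed locus of a class are $L$-classes. For each of them,
let $V$ be the variety of closed $L$-orbits, with finite stabilizer in $L/A$, of
points of $\MM'^{\,\rm aff}$ with $c_j\in C_j'$ and $\Phi=1$. By reduction, $V$
is a symplectic orbifold of pure dimension
\[
d=2g\dim L+\textstyle\sum\dim C_j'-2\dim(L/A).
\]
Its form is the Atiyah--Bott--Goldman form \cite{AMM}. The map $Q'\to Q$ is
finite by Luna's theorem \cite{Lun}, and it sends $V$ into $\cM$. Since $M$ is an
irreducible component of $\cM$, the image of some component of some $V$ has
closure $M$. Thus $\dim M=d$.

Consider the fiber $X'_1$ of the stable family of $\MM'$ at $t=1$. The map
$X_1'\to Q$ is semismall by Lemma \ref{le-W}. A point over $V$ is stable for
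every choice of Borel subgroups at the $n+1$ punctures. By \eqref{eq-springer},
the fiber over it has dimension
\[
\dim(N\cap L)+\tfrac12\textstyle\sum(\dim\tC_{s_j'}-\dim C_j')=\tfrac12(D'-d).
\]
So $M$ is relevant. By Lemmas \ref{le-log} and \ref{le-indep}, the symplectic
form of $X_1'$ takes a single value $\omega_M\in\Olog$ over the generic point of
$M$, and $\omega_M$ pulls back to the form of $V$. Propositions \ref{pr-fibers}
and \ref{pr-descent} complete the proof.\qed

\subsection{Proof of Corollary \ref{co-num}}
The first statement restates the Lefschetz isomorphisms. Next,
$\gr_0IH_c^j(M)\cong\gr_{2d}IH_c^{j+d}(M)$. The group $IH_c^i(M)$ has weights at
most $i$, vanishes for $i>2d$, and is one-dimensional of weight $2d$ for $i=2d$.
This gives the second statement. For smooth $M$, $\gr_0H_c^j(M)$ is the reduced
cohomology in degree $j-1$ of the dual boundary complex \cite{Pa}.\qed

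\subsection{Proof of Corollary \ref{co-prod}}
Take $g=0$, and choose the $s_j$ as above. Here $T_0=T$. Consider the points
$([x],t)\in Q\times T^\circ$ with $x\in\prod C_j$ and $\Phi(x)=t$. They form a
set of dimension $\sum\dim C_j-\dim G$, which dominates $T$ by hypothesis. Let
$Y$ be a component of its closure that dominates $T$.

Since $\dim X=\dim\MM-\dim G$, equation \eqref{eq-springer} shows that $Y$ is
relevant for $p$. So the direct image with compact support of $IC_Y$ on $T$ is,
up to a shift, a summand of $R\mu_!\QQ_X$. Its general stalk is the compactly
supported intersection cohomology of a general fiber of $Y\to T$, which is
nonzero. By Theorem \ref{th-family} all its stalks are nonzero, so $Y\to T$ is
surjective.

Thus for every $t\in T$ there is $x\in\prod\overline{C_j}$ such that the
semisimple part of $\Phi(x)$ is conjugate to $t$.\qed

\subsection{An example}
Let $G=SL_2$, $g=1$ and $n=0$. For $t\neq\pm1$, $X_t$ is the smooth cubic surface
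$x^2+y^2+z^2-xyz-2={\rm tr}\,t$. Its group $H^2$ has dimension $5$, with one
class of weight $4$ and four of weight $2$. At $t=1$ all local systems are
reducible, and $\cM=(T\times T)/W$ has four nodes. The fiber $X_1$ is the minimal
resolution of $\cM$, and its exceptional curves supply the four classes of
weight $2$. The remaining summand is $IH^*(\cM)=\CC[\varpi]/(\varpi^2)$, which
is Lefschetz of center $2$.

\end{document}
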